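\documentclass[11pt,leqno]{article}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\def\CC{\mathbb C}
\def\F{\mathbb F}
\def\K{\mathcal K}
\def\M{\mathcal M}
\def\vp{\varepsilon}
\def\tr{\mathrm{tr}}
\def\bo{\mathbin{\bar\otimes}}

\begin{document}
\title{The von Neumann--Day problem\\ from the operator space viewpoint}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $M_1,M_2,M_3$ be arbitrary non-injective von Neumann algebras. We prove that the free group factor $L(\F_\infty)$ is completely isometric to a completely contractively complemented subspace of $B(\ell_2)\bo M_1\bo M_2\bo M_3$. Thus, after passing to the stabilized tensor cube, the free group factor is the only obstruction to injectivity. The main tool is an uncertainty principle for operators on a threefold tensor product. The proof needs only a spectral gap in each of three $C^*$-algebras. We show that in this generality one algebra is not enough: there is a $C^*$-algebra with such a gap through which the spaces $R_n\cap C_n$ do not factor uniformly.
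\end{abstract}

The von Neumann--Day problem asks whether every non-amenable group contains the free group $\F_2$. The answer is negative \cite{Ol}, but it becomes positive if containment is understood in a geometric \cite{Wh} or a measurable \cite{GL} sense. For $\mathrm{II}_1$ factors the literal question has also just been answered negatively: the factor of Thompson's group is non-injective and contains no copy of $L(\F_2)$ \cite{Th}. In this paper we prove a positive result in the category of operator spaces. It applies to all von Neumann algebras.

Given operator spaces $X,Y$, let
$$C(X,Y)=\inf\{\|v\|_{cb}\|w\|_{cb}\mid w:X\to Y,\ v:Y\to X,\ vw=Id_X\}.$$
We write $X\prec Y$ if there is such a factorization with $v,w$ completely contractive. Let $F_n=R_n\cap C_n$ be the span of the vectors $\delta_j=e_{1j}\oplus e_{j1}$ ($1\le j\le n$). Haagerup and Pisier \cite{HP} showed that $\delta_j\mapsto\lambda(g_j)$ has cb-norm at most $2$ when the $g_j$ are free generators, and that
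\begin{equation}\label{hp}
C(F_n,L(\F_\infty))\le 2,\qquad C(F_n,B)\ge(1+\sqrt n)/2
\end{equation}
for any injective $B$. The second bound extends to $C^*$-algebras with the weak expectation property (WEP). Pisier and Roydor \cite[\S 11]{PR} recently proved a converse, on which their results on strong similarity rest: $\inf_n n^{-1/2}C(F_n,M)=0$ for any non-injective von Neumann algebra $M$. Their argument does not produce any free object inside $M$.

Our main result (Theorem \ref{main}) is that
$$L(\F_\infty)\prec B(\ell_2)\bo M_1\bo M_2\bo M_3$$
whenever $M_1,M_2,M_3$ are non-injective. We assume nothing on their type, exactness or Connes embeddability. In particular the constants $C(F_n,B(\ell_2)\bo M\bo M\bo M)$ are at most $2$ if $M$ is not injective, and of order $\sqrt n$ if it is. A related theorem of Roydor \cite{Ro} locally embeds the full algebra $C^*(\F_\infty)$ in non-nuclear $C^*$-algebras, assuming the local lifting property.

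The paper is organized as follows. In \S\ref{bg} we recall how non-injectivity produces unitaries with a spectral gap. In \S\ref{gap} we make this gap almost optimal and convert it into a paradoxical decomposition. In \S\ref{pp} we prove an approximate ping-pong lemma. The heart of the argument is the uncertainty principle of \S\ref{unc}, which is where three factors are needed. The main theorem and its consequences are in \S\ref{inj}. In \S\ref{ex} we use the maximal tensor product to show that the $C^*$-algebraic form of the theorem fails for a single factor. We do not know whether one or two factors suffice for von Neumann algebras.

We abbreviate completely contractive by c.c. We write $\K$ for the compact operators on $\ell_2$ and $|g|$ for word length. Unmarked tensor products of $C^*$-algebras are minimal. The letter $c$ denotes numerical constants.

\section{Background on spectral gaps}\label{bg}

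For a finite family $x=(x_j)$ in a $C^*$-algebra $A$ we set
$$|x|_{oh}=\Big\|\sum x_j\otimes\bar x_j\Big\|_{A\otimes_{\min}\bar A}^{1/2}.$$
If $A\subset B(H)$, then $|x|_{oh}^2$ is the norm of $\xi\mapsto\sum x_j\xi x_j^*$ on the Hilbert--Schmidt class. Also $|x|_{oh}$ is the cb-norm of the map $OH_n\to A$ taking the basis to $(x_j)$. Hence it decreases when terms are deleted or a c.c. map is applied, and on a direct sum it is the supremum over the summands. Haagerup's Cauchy--Schwarz inequality reads
\begin{equation}\label{cs}
\Big\|\sum x_j\otimes\bar y_j\Big\|_{\min}\le|x|_{oh}|y|_{oh}.
\end{equation}
See \cite[\S 7]{P1} for these facts. The analogue for the maximal norm, used only in \S\ref{ex}, is due to Pisier \cite{P3} and Haagerup (see \cite[Ch. 22--23]{P2}).

\begin{thm}\label{max}
Let $M$ be a von Neumann algebra in standard form, with involution $J$. For $x_1,\dots,x_n\in M$ we have
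$$\Big\|\sum x_j\otimes\bar x_j\Big\|_{M\otimes_{\max}\bar M}=\Big\|\sum x_jJx_jJ\Big\|.$$
The square root of this number is the norm of $(x_j)$ in the complex interpolation space of parameter $1/2$ between the row and column norms on $M^n$. In particular, applying a map $u$ into another von Neumann algebra multiplies this number by at most $\|u\|_{cb}^2$.
\end{thm}

\begin{dfn}\label{dgap}
A unital $C^*$-algebra $A$ \emph{has a gap} if there are a state $f$ on $A$ and unitaries $u_1,\dots,u_m\in A$ such that
$$|u|_{oh}^2<m\qquad\text{and}\qquad f(u_sx)=f(xu_s)\quad(x\in A,\ 1\le s\le m).$$
We then denote by $D$ the $C^*$-algebra generated by the $u_s$. Note that $f(dx)=f(xd)$ for all $d\in D$ and $x\in A$.
\end{dfn}

\begin{lem}\label{corner}
If $M$ is a non-injective von Neumann algebra, some corner $p(B(\ell_2)\bo M)p$ has a gap.
\end{lem}

\begin{proof}
Let $\tilde M\subset B(L_2(\mathbb R))\bo M$ be the crossed product of $M$ by a modular group. It is semifinite, it is the fixed point algebra of an action of $\mathbb R$, and $M$ is isomorphic to the fixed point algebra of the dual action on $\tilde M$ \cite[Ch. X, XII]{Ta}. Invariant means give conditional expectations $E:B(L_2(\mathbb R))\bo M\to\tilde M$ and $\tilde M\to M$. So $\tilde M$ is not injective, and hence it has a finite non-injective corner.

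By the Connes--Haagerup criterion (\cite{Co}, \cite[\S 2]{H2}), a finite non-injective algebra has a non-zero direct summand containing unitaries $u_1,\dots,u_m$ with $|u|_{oh}^2<m$. Write this summand as $p\tilde Mp$, let $\tau$ be a tracial state on it, and take $f=\tau\circ E$.
\end{proof}

\section{From a gap to a paradoxical decomposition}\label{gap}

The first lemma is a variant of the zig-zag product \cite{RVW,BST} in its almost Ramanujan form \cite{BT,JMRW}. Since we may use matrices of any size, there is a short proof.

\begin{lem}\label{ram}
Let $\vp>0$ and let $A$ have a gap. For all large $N$ there are an integer $K$ and unitaries $x_1,\dots,x_N\in M_K(D)$ with $|x|_{oh}^2\le N^{1/2+\vp}$.
\end{lem}

\begin{proof}
Fix an integer $q>\max(1,1/\vp)$ and let $d=\lceil N^{1/q}\rceil$. Replacing $(u_s)$ by the family of all products of a large fixed length, we may assume that $\rho=|u|_{oh}^2/m$ is at most $(2d)^{-q}$.

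For each pair $i<j$ in $\{1,\dots,q\}$ take a copy $H_{ij}=H_{ji}$ of $\CC^m$, and let $M_K=B(\bigotimes_{i<j}H_{ij})$. Let $U_{ij}=\sum_se_{ss}\otimes u_s\in M_K(D)$, where $e_{ss}$ acts on $H_{ij}$. Put $G_i=\prod_{j>i}U_{ij}$. Let $E_{ij}$ be the projection of $H_{ij}\otimes\bar H_{ij}$ onto the vector $\sum e_s\otimes\bar e_s$, and let $E_i=\prod_{j\ne i}E_{ij}$. Then
\begin{equation}\label{zz}
\|E_{ij}(U_{ij}\otimes\bar U_{ij})E_{ij}\|=\rho .
\end{equation}
Quantum expanders exist in every dimension (\cite{Has}, \cite[Appendix]{P4}). That is, there are unitaries $h^i_1,\dots,h^i_d$ on $\bigotimes_{j\ne i}H_{ij}$ such that
$$d^{-1}\sum\nolimits_ah_a^i\otimes\bar h_a^i=E_i+\Delta_i,\qquad\|\Delta_i\|\le\min(1,c\,d^{-1/2}).$$

Consider the $d^q$ unitaries $x_a=h^1_{a_1}G_1h^2_{a_2}\cdots G_{q-1}h^q_{a_q}$. We have
$$d^{-q}\sum x_a\otimes\bar x_a=(E_1+\Delta_1)(G_1\otimes\bar G_1)(E_2+\Delta_2)\cdots(E_q+\Delta_q).$$
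Expand this product. Suppose a term contains $E_i$ and $E_j$ with $i<j$. The only factor between them that acts on $H_{ij}\otimes\bar H_{ij}$ is $U_{ij}\otimes\bar U_{ij}$, so by \eqref{zz} the term has norm at most $\rho$. Each of the other $q+1$ terms has norm at most $(c\,d^{-1/2})^{q-1}$. Thus
$$|x|_{oh}^2\le1+(q+1)c^{q-1}d^{(q+1)/2}=O(N^{1/2+1/(2q)}).$$
It remains to keep $N$ of the $x_a$.
\end{proof}

In the next lemma one should think of $u_s$ as an edge of a graph, and of $T_s$ as the probability that this edge is assigned to its origin rather than to its endpoint. Each vertex then receives few edges.

\begin{lem}\label{orient}
Let $u_1,\dots,u_N$ be unitaries on $H$ with $|u|_{oh}^2\le k$, and let $r>0$. There are operators $0\le T_s\le1$ on $H$ such that
$$r\sum T_s+r^{-1}\sum u_s(1-T_s)u_s^*\le k.$$
\end{lem}

\begin{proof}
The families $(T_s)$ form a weak* compact convex set. By the minimax theorem it suffices to achieve the inequality against one given density operator $a$. Put $b_s=u_s^*au_s$ and let $T_s$ be the spectral projection of $ra-r^{-1}b_s$ for $(-\infty,0]$. The Powers--St\o rmer inequality $\|y^{1/2}-z^{1/2}\|_2^2\le\|y-z\|_1$ for $y,z\ge0$ \cite{PS} gives
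$$r\,\tr(aT_s)+r^{-1}\tr(b_s(1-T_s))=\tfrac12\big(r+r^{-1}-\|ra-r^{-1}b_s\|_1\big)\le\tr(u_sa^{1/2}u_s^*a^{1/2}).$$
The sum over $s$ is at most $|u|_{oh}^2$.
\end{proof}

\begin{rem}\label{one}
Let $f$ be a state on a $C^*$-algebra $B$. Suppose $x_1,\dots,x_n$ lie in the centralizer of $f$ and $f(x_i^*x_j)=\delta_{ij}$. Then
$$v(b)=\sum f(x_j^*b)\delta_j=\sum f(bx_j^*)\delta_j$$
is c.c. from $B$ to $F_n$. Indeed, the first expression is a column and the second is a row of the GNS representation. Hence
\begin{equation}\label{fn}
C(F_n,B)\le\|\delta_j\mapsto x_j\|_{cb}.
\end{equation}
Take the unitaries of Lemma \ref{ram} with $N=n$. Tensor them with the $n$ characters of $\mathbb Z/n\mathbb Z$, viewed as diagonal matrices, to make them orthonormal. This does not change $|x|_{oh}$. Lemma \ref{orient} with $r=1$ splits $x_j=x_jT_j+x_j(1-T_j)$ into a column and a row, each of norm at most $|x|_{oh}$. So for a single algebra with a gap we get
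\begin{equation}\label{quarter}
C(F_n,\K\otimes A)\le n^{1/4+o(1)}.
\end{equation}
\end{rem}

\section{Approximate ping-pong}\label{pp}

Let $\Sigma=\{g_1^{\pm1},g_2^{\pm1}\}\subset\F_2$. For $\eta=0$ the next lemma expresses the familiar fact that boundary representations of $\F_2$ are tempered (see \cite{Ku}). We need a version that is stable under perturbation, uniformly over all operator coefficients.

\begin{lem}\label{ping}
For any $R$ and $\vp>0$ there is $\eta>0$ with the following property. Let $V$ be a unitary representation of $\F_2$ on $H$, and let $Q_a\ge0$ ($a\in\Sigma$) be operators on $H$ such that
\begin{equation}\label{pong}
Q_a+V(a)Q_{a^{-1}}V(a)^*=1\quad(a\in\Sigma),\qquad\sum\nolimits_aQ_a\le1+\eta.
\end{equation}
Then for any coefficients $b_g$ in any $C^*$-algebra
\begin{equation}\label{dom}
\Big\|\sum\nolimits_{|g|\le R}b_g\otimes V(g)\Big\|\le(1+\vp)\Big\|\sum\nolimits_{|g|\le R}b_g\otimes\lambda(g)\Big\|.
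\end{equation}
\end{lem}

\begin{proof}
For a reduced word $w=w'a$ with $a\in\Sigma$, let
$$Q_w=V(w')Q_aV(w')^*=V(w)(1-Q_{a^{-1}})V(w)^*.$$
Let $Q_e=1$ and $P_w=V(w)(1+\eta-\sum Q_a)V(w)^*\ge0$. Then $Q_w+\eta=P_w+\sum Q_{wb}$, where $wb$ runs over the reduced one letter extensions of $w$. Fix an integer $L\ge2$ and assume that $\beta=\eta\,\#\{w:|w|\le L\}$ is at most $1$. By induction
\begin{equation}\label{lev}
1\le\sum\nolimits_{|w|=\ell}Q_w+\sum\nolimits_{|w|<\ell}P_w\le1+\beta\qquad(1\le\ell\le L+1).
\end{equation}
Define $W$ from $H$ to the sum of two copies of $\ell_2(\F_2)\otimes H$ by
$$W\xi=L^{-1/2}\Big(\sum_{1\le|w|\le L}\delta_w\otimes Q_w^{1/2}\xi\ ,\ \sum_{|w|\le L}(L-|w|)^{1/2}\delta_w\otimes P_w^{1/2}\xi\Big).$$
Averaging \eqref{lev} over $1\le\ell\le L$ gives $1\le W^*W\le1+\beta$.

Let $\Pi$ be the sum of two copies of $\lambda\otimes V$. We compare $W$ with $\Pi(a)WV(a)^*$ for $a\in\Sigma$. Since $V(a)Q_wV(a)^*=Q_{aw}$ for $w\notin\{e,a^{-1}\}$, the first components differ only at $e$, at $a$, and at words of length $L$ or $L+1$. Since $V(a)P_wV(a)^*=P_{aw}$, the second components differ only through their scalar weights, by at most $1$, and only for $|w|\le L$. Using \eqref{lev} we find
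$$\|WV(a)-\Pi(a)W\|^2\le\big(2+3(1+\beta)\big)/L\le8/L.$$
By Fell's absorption principle $\Pi$ is a multiple of $\lambda$. Also $\|b_h\|\le\|\sum b_g\otimes\lambda(g)\|$ for each $h$. Therefore \eqref{dom} holds with the constant
$$(1+\beta)^{1/2}+R\,(8/L)^{1/2}\,\#\{g:|g|\le R\}.$$
Choose first $L$ and then $\eta$.
\end{proof}

\section{An uncertainty principle for three tensor factors}\label{unc}

We start with a standard property of random bases, in the spirit of Kashin \cite{Ka}. Throughout this section $N\ge9$ and
$$\theta=(40N^{-1}\log N)^{1/2}.$$

\begin{lem}\label{bases}
There are four orthonormal bases of $\CC^N$ with the following property. If $(p_s)$ and $(q_t)$ are the rank one projections of two different ones, then for every integer $k\ge1$
\begin{equation}\label{rip}
\Big\|\sum\nolimits_{s\in S}p_s\sum\nolimits_{t\in S'}q_t\Big\|\le\theta\sqrt k\qquad\text{whenever }|S|,|S'|\le k.
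\end{equation}
\end{lem}

\begin{proof}
Choose the bases independently according to Haar measure. For fixed unit vectors $\xi,\zeta$ and a Haar unitary $U$, the probability that $|\langle U\xi,\zeta\rangle|^2>y$ is at most $e^{-(N-1)y}$. For $y=\theta^2k/4$ this is at most $N^{-8k}$. There are at most $N^{2k}$ pairs of $k$-element sets. The sphere of $\CC^k$ has a $\frac14$-net with at most $9^{2k}$ points, and such nets compute operator norms within a factor $2$. So the probability of failure is at most $6\sum_{k\ge1}N^{-2k}<1$.
\end{proof}

Fix two of these bases. In particular $\|p_sq_t\|\le\theta$. Call a family $(T_s)_{s\le N}$ of self-adjoint contractions \emph{$k$-sparse} if $\sum T_s^2\le k$. Given families $(X_{i,s})$ and $(Y_{i,t})$ of self-adjoint contractions on Hilbert spaces $H_i$ ($i=1,2,3$), put
\begin{equation}\label{XY}
X=\sum p_s\otimes X_{1,s}\otimes X_{2,s}\otimes X_{3,s},\qquad Y=\sum q_t\otimes Y_{1,t}\otimes Y_{2,t}\otimes Y_{3,t}.
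\end{equation}
We look for conditions that make $\|XY\|$ small. The first one is essentially the overlap estimate for monogamy of entanglement games in \cite{TFKW}.

\begin{lem}\label{two}
If $(X_{i,s})$ is $k$-sparse and $(Y_{j,t})$ is $k'$-sparse for some $i\ne j$, then $\|XY\|\le\theta\sqrt{kk'}$.
\end{lem}

\begin{proof}
After removing a contraction on each side, it suffices to bound $\sum p_sq_t\otimes X_{i,s}Y_{j,t}$. The operators $X_{i,s}$ and $Y_{j,t}$ commute. So for vectors with components $(\xi_t)$ and $(\zeta_s)$ in the two bases, the matrix coefficient has modulus at most
$$\theta\sum\nolimits_{s,t}\|X_{i,s}\xi_t\|\,\|Y_{j,t}\zeta_s\|\le\theta\sqrt{kk'}\,\|\xi\|\,\|\zeta\|.\qedhere$$
\end{proof}

This gives nothing when $k,k'\ge\sqrt N$, whereas \S\ref{gap} only provides $N^{1/2+\vp}$. A third factor allows us to cross this threshold.

\begin{pro}\label{three}
There is a sequence $\eta_N\to0$ such that $\|XY\|\le\eta_N$ whenever the six families in \eqref{XY} are $N^{0.501}$-sparse.
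\end{pro}

To prove this we split a sparse family in two parts. The first part is controlled by a measurement whose outcome is a small set of indices, so that \eqref{rip} applies to it. The second part is spread out on every vector. The measurement is a variant of the ``pretty good measurement'', whose use for such purposes goes back to \cite{KT}.

\begin{lem}\label{split}
Let $(T_s)_{s\le N}$ be $k$-sparse on a finite dimensional space, where $k\ge1$ is an integer, and let $0<\delta\le1$. There are operators $E_S\ge0$, indexed by the sets $S\subset\{1,\dots,N\}$ with $|S|\le k$, and operators $0\le Z_s\le1$, such that
\begin{equation}\label{cl}
\sum\nolimits_SE_S=1,\qquad Z_s\le\delta^{-1}\sum\nolimits_{S\ni s}E_S,
\end{equation}
and such that the operators $A_s=(1-Z_s)T_s^2(1-Z_s)$ satisfy
\begin{equation}\label{flat}
\sum\nolimits_s\|A_s\psi\|^6\le c\,\delta k\log^2N\qquad(\|\psi\|=1).
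\end{equation}
\end{lem}

Note that \eqref{cl} implies $\sum Z_s\le k/\delta$.

\begin{proof}
We first claim that we can achieve \eqref{cl} together with
\begin{equation}\label{kf}
\sum\nolimits_{s\in S}A_s\le\delta'k\quad\text{for all }|S|\le k,\qquad\text{where }\delta'=c\,\delta\log N.
\end{equation}
The families $(Z_s)$ allowed by \eqref{cl} form a compact convex set. Given $\rho_S\ge0$ with $\sum\tr\rho_S=1$, the quantity
$$\Phi=\sum\nolimits_S\sum\nolimits_{s\in S}\tr(\rho_SA_s)$$
is convex in $(Z_s)$ and linear in $(\rho_S)$. By the minimax theorem it suffices to obtain $\Phi\le\delta'k$ for one given $(\rho_S)$.

Round the eigenvalues of $\sum\rho_S$ up to powers of $2$, replacing $0$ by a very small power. This gives $\sigma=\sum_i2^{-i}P_i\ge\sum\rho_S$, where the $P_i$ are projections with sum $1$ and $\tr\,\sigma\le3$. Adding the difference to $\rho_\emptyset$ does not change $\Phi$, so we may assume $\sigma=\sum\rho_S$. Put
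$$F_S=\sigma^{-1/2}\rho_S\sigma^{-1/2},\qquad E_S=\sum\nolimits_iP_iF_SP_i.$$
Let $Z_s$ be the spectral projection of $\sum_{S\ni s}E_S$ for $(\delta,\infty)$. Then \eqref{cl} holds and $Z_s$ commutes with the $P_i$.

The positive operator $G_s=(1-Z_s)(\sum_{S\ni s}F_S)(1-Z_s)$ satisfies $P_iG_sP_i\le\delta$. Hence $\|P_iG_sP_j\|\le\delta$ for all $i,j$, and
$$\Phi=\sum\nolimits_s\tr(T_s^2\sigma^{1/2}G_s\sigma^{1/2})\le\delta\sum\nolimits_{i,j}\alpha_{ij},\qquad\alpha_{ij}=2^{-(i+j)/2}\sum\nolimits_s\|P_jT_s^2P_i\|_1.$$
Let $\omega_i=2^{-i}\tr P_i$, so that $\sum\omega_i\le3$. The Cauchy--Schwarz inequality gives $\alpha_{ij}\le k(\omega_i\omega_j)^{1/2}$. Since $\|P_jT_s^2P_i\|_1\le\tr P_i$, we also have $\alpha_{i,i+n}\le N2^{-n/2}\omega_i$. As $\alpha_{ij}=\alpha_{ji}$, it follows that
$$\sum\nolimits_{i,j}\alpha_{ij}\le6\sum\nolimits_{n\ge0}\min(k,N2^{-n/2})\le c\,k\log N.$$
This proves the claim.

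Now let $\|\psi\|=1$ and $a_s=\langle A_s\psi,\psi\rangle$. Then $\|A_s\psi\|^2\le a_s\le1$ and
$$\sum a_s\le2\sum\|T_s\psi\|^2+2\sum\|Z_s\psi\|^2\le4k/\delta.$$
By \eqref{kf}, the $k$ largest $a_s$ have sum at most $\delta'k$ and the others are at most $\delta'$. Thus $\sum a_s^3\le\delta'k+4\delta'^2k/\delta$, which gives \eqref{flat}.
\end{proof}

Next we show that \eqref{flat} in one factor improves the bound of Lemma \ref{two} for the other two. We write $\mathrm{spr}$ for the spectral radius.

\begin{lem}\label{mom}
Consider positive contractions $A_s,A'_t$ on $H_1$, $B_s,B'_t$ on $H_2$ and $C_s,C'_t$ on $H_3$, with $\dim H_1<\infty$. Assume that
$$\sum\nolimits_s\|A_s\psi\|^6\le\gamma k\|\psi\|^6\qquad(\psi\in H_1),$$
and that each of the other five families has sum at most $k$. Then
$$\mathrm{spr}\Big(\big(\sum p_s\otimes A_s\otimes B_s\otimes C_s\big)\big(\sum q_t\otimes A'_t\otimes B'_t\otimes C'_t\big)\Big)\le\theta^2k^2\gamma^{1/6}.$$
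\end{lem}

\begin{proof}
The $\ell$-th power of this operator is $\sum_wp_w\otimes A_w\otimes B_w\otimes C_w$. Here $w=(s_1,t_1,\dots,s_\ell,t_\ell)$ and $A_w=A_{s_1}A'_{t_1}\cdots A_{s_\ell}A'_{t_\ell}$, and similarly for $p_w,B_w,C_w$. We have
$$\|p_w\|\le\theta^{2\ell-1},\qquad\sum B_w^*B_w\le k^{2\ell},\qquad\sum C_wC_w^*\le k^{2\ell}.$$
For unit vectors $\xi,\zeta$, the numbers $b_w=\|B_w\xi\|\,\|C_w^*\zeta\|$ therefore satisfy $b_w\le1$ and $\sum b_w\le k^{2\ell}$. By H\"older's inequality the corresponding matrix coefficient of the $\ell$-th power has modulus at most
$$\theta^{2\ell-1}\sum\|A_w\|b_w\le\theta^{2\ell-1}\Big(\sum\|A_w\|^6\Big)^{1/6}k^{5\ell/3}.$$
Since $\sum_t\|A'_t\psi\|^6\le k\|\psi\|^6$, iteration gives $\sum_w\|A_w\psi\|^6\le(\gamma k^2)^\ell\|\psi\|^6$. Letting $\psi$ run over an orthonormal basis we get
$$\Big(\sum\|A_w\|^6\Big)^{1/6}\le(\dim H_1)(\gamma k^2)^{\ell/6}.$$
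The dimension disappears when we take $\ell$-th roots and let $\ell\to\infty$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{three}]
Compressing a family preserves sparsity, and finite dimensional compressions converge strongly. So we may assume that the $H_i$ are finite dimensional. Let
$$k=\lceil N^{0.501}\rceil,\qquad\delta_1=N^{-0.02},\qquad\delta_2=N^{-0.3},\qquad\gamma_i=c\,\delta_i\log^2N.$$
Apply Lemma \ref{split} to $(X_{1,s})$ with $\delta_1$, obtaining $Z_s,E_S$ on $H_1$. Apply it to $(Y_{2,t})$ with $\delta_2$, obtaining $Z'_t,E'_S$ on $H_2$. Put $Z=\sum p_s\otimes Z_s\otimes1\otimes1$ and $Z'=\sum q_t\otimes1\otimes Z'_t\otimes1$. Then
\begin{equation}\label{terms}
XY=X(1-Z)Y+XZ(1-Z')Y+XZZ'Y.
\end{equation}

Recall that $\|ab\|^2=\mathrm{spr}(a^*a\,bb^*)$. With $a=X(1-Z)$ and $b=Y$, Lemma \ref{mom} gives
$$\|X(1-Z)Y\|\le\theta k\gamma_1^{1/12}.$$
With $a=XZ$ and $b=(1-Z')Y$ we use the same lemma, exchanging the two bases and also $H_1$ with $H_2$. Since $\sum Z_sX_{1,s}^2Z_s\le k/\delta_1$, it applies with $k/\delta_1$ in place of $k$. Thus
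$$\|XZ(1-Z')Y\|\le\theta k\delta_1^{-1}\gamma_2^{1/12}.$$

For the last term, let $W:H_1\to\bigoplus_SH_1$ be the isometry with components $E_S^{1/2}$. Let $\chi_s$ be the projection onto the summands with $S\ni s$. As $Z_s^2\le\delta_1^{-1}W^*\chi_sW$, we can write $Z_s=a_s\chi_sW$ with $\|a_s\|\le\delta_1^{-1/2}$. Similarly $Z'_t=W'^*\chi'_tb_t$ with $\|b_t\|\le\delta_2^{-1/2}$. Omitting $H_3$, we have
$$ZZ'=\Big(\sum p_s\otimes a_s\otimes W'^*\Big)\Big(\sum p_sq_t\otimes\chi_s\otimes\chi'_t\Big)\Big(\sum q_t\otimes W\otimes b_t\Big).$$
The middle factor is a direct sum of the operators in \eqref{rip}. Hence $\|ZZ'\|\le\theta(k/(\delta_1\delta_2))^{1/2}$.

Up to constants and powers of $\log N$, the three terms of \eqref{terms} are thus bounded by $N^{0.001-0.02/12}$, $N^{0.021-0.025}$ and $N^{-0.0895}$. All three exponents are negative.
\end{proof}

\section{Non-injectivity and the free group factor}\label{inj}

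\begin{thm}\label{main}
Let $M_1,M_2,M_3$ be non-injective von Neumann algebras. Then
$$L(\F_\infty)\prec B(\ell_2)\bo M_1\bo M_2\bo M_3.$$
\end{thm}

This will follow from a local statement about $C^*$-algebras.

\begin{thm}\label{local}
Let $A_1,A_2,A_3$ have a gap, with $D_i\subset A_i$ as in Definition \ref{dgap}. For any $R$ and $\vp>0$ there are an integer $K$ and a unitary representation
$$V:\F_2\to M_K(D_1\otimes D_2\otimes D_3)$$
that satisfies \eqref{dom} and such that $(\tr\otimes Id)(V(g))=0$ for $0<|g|\le2R$.
\end{thm}

\begin{proof}
Let $N$ be large, and put $k=N^{0.5001}$ and $\Lambda=N^{0.0002}$. For each $i$, Lemma \ref{ram} gives unitaries $u_{i,1},\dots,u_{i,N}$ in a matrix algebra over $D_i$ with $|u_i|_{oh}^2\le k$. Represent this algebra faithfully on a Hilbert space $H_i$.

\emph{Levels in one factor.} Fix $i$ and drop it from the notation. For $l\in\{0,\pm2,\pm4\}$ let $(T_s(l))$ be given by Lemma \ref{orient} with $r=\Lambda^l$, so that
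$$\sum T_s(l)\le k\Lambda^{-l},\qquad\sum u_s(1-T_s(l))u_s^*\le k\Lambda^l.$$
Put $T_s(6)=0$ and $T_s(-6)=1$. For $h\in I=\{\pm1,\pm3,\pm5\}$ define the self-adjoint contractions
$$X^-_s(h)=T_s(h-1)-T_s(h+1),\qquad X^+_s(h)=u_sX^-_s(-h)u_s^*.$$
Then $\sum_hX^\pm_s(h)=1$. Using $(a-b)^2\le2a^2+2b^2$ for self-adjoint $a,b$, we see that
\begin{equation}\label{sp}
(X^\pm_s(h))_s\ \text{ is $4k\Lambda^{1-h}$-sparse whenever }h\ge-3.
\end{equation}

\emph{Combining the factors.} Let $\mathcal I\subset I^3$ consist of the triples with at least two positive entries, except that the permutations of $(1,1,-5)$ are replaced by those of $(-1,-1,5)$. For each $h\in I^3$, exactly one of $h$ and $-h$ is in $\mathcal I$. Put $w_s=u_{1,s}\otimes u_{2,s}\otimes u_{3,s}$ and
$$\Gamma_s^\pm=\sum\nolimits_{h\in\mathcal I}X^\pm_{1,s}(h_1)\otimes X^\pm_{2,s}(h_2)\otimes X^\pm_{3,s}(h_3).$$
Then
\begin{equation}\label{comp}
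\Gamma_s^++w_s\Gamma_s^-w_s^*=1.
\end{equation}

We claim that any $h,h'\in\mathcal I$ satisfy one of the following:
\begin{itemize}
\item[(a)] $h_i+h'_j\ge4$ for some $i\ne j$;
\item[(b)] all six entries are at least $-3$.
\end{itemize}
Every triple in $\mathcal I$ has two entries $\ge-1$, so (a) holds if $5$ occurs in $h$ or $h'$. If it does not, both triples have two entries $\ge1$, so (a) holds if $3$ occurs. In the remaining case each triple is a permutation of some $(1,1,l)$ with $l\ne-5$, and (b) holds. This proves the claim.

\emph{The representation.} Index the bases of Lemma \ref{bases} by $\Sigma$, writing them as $(e_s^a)$ with projections $(p_s^a)$. For $g\in\{g_1,g_2\}$ define, on $\CC^N\otimes H_1\otimes H_2\otimes H_3$,
$$V(g)(e_s^{g^{-1}}\otimes\xi)=e_s^g\otimes w_s\xi,\qquad Q'_{g^{\pm1}}=\sum\nolimits_sp_s^{g^{\pm1}}\otimes\Gamma_s^\pm.$$
This defines a unitary representation $V$ in a matrix algebra over $D_1\otimes D_2\otimes D_3$. By \eqref{comp}, the self-adjoint operators $Q'_a$ satisfy the identities in \eqref{pong}.

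For $a\ne b$, the product $Q'_aQ'_b$ is a sum of $|\mathcal I|^2$ products $XY$ as in \eqref{XY}. In case (a), Lemma \ref{two} and \eqref{sp} give $\|XY\|\le4\theta k/\Lambda$, which tends to $0$. In case (b) the six families are $4N^{0.5009}$-sparse, and Proposition \ref{three} applies for large $N$. Therefore
$$\kappa_N=\max\nolimits_{a\ne b}\|Q'_aQ'_b\|\longrightarrow0.$$

Let $\chi(y)=\min(1,\max(y,0))$ and $Q_a=\chi(Q'_a)$. Since $\chi(1-y)=1-\chi(y)$, the $Q_a$ still satisfy the identities in \eqref{pong}. Since $|\chi(y)|\le|y|$, we have $\|Q_aQ_b\|\le\kappa_N$ for $a\ne b$. Thus $(\sum Q_a)^2\le\sum Q_a+12\kappa_N$, whence $\sum Q_a\le1+12\kappa_N$.

Finally, tensor $V$ with the regular representation of a finite quotient of $\F_2$ in which the ball of radius $2R$ embeds, and replace $Q_a$ by $1\otimes Q_a$. This preserves \eqref{pong} and ensures the trace condition. For large $N$, Lemma \ref{ping} yields \eqref{dom}.
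\end{proof}

\begin{cor}\label{cstar}
If $A_1,A_2,A_3$ have a gap, then $C(F_n,\K\otimes A_1\otimes A_2\otimes A_3)\le2$ for all $n$.
\end{cor}

\begin{proof}
Choose $n$ elements $h_j\in\F_2$ that freely generate a subgroup, and take $R\ge\max|h_j|$. Apply \eqref{fn} to $x_j=V(h_j)$ and to the product of the normalized trace with the three given states. By \eqref{dom} the resulting bound is $2(1+\vp)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $A_i$ be the corner given by Lemma \ref{corner} for $M_i$, with its state $f_i$, and let $A=A_1\bo A_2\bo A_3$. The $f_i$ need not be normal. Nevertheless the slice map $Id\otimes f_2:A_1\bo A_2\to A_1$ is well defined by
$$\omega\big((Id\otimes f_2)(x)\big)=f_2\big((\omega\otimes Id)(x)\big)\qquad(\omega\in(A_1)_*).$$
It is unital, positive and $A_1$-bimodular, and it vanishes on commutators with $1\otimes D_2$. Taking successive slices we obtain a state on $A$ with $D_1\otimes D_2\otimes D_3$ in its centralizer.

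By \cite{H1,DH} there are finitely supported functions $m_k$ on $\F_2$ that tend pointwise to $1$ and define c.c. Fourier multipliers on $L(\F_2)$. Choose $R_k\ge k$ so that $m_k$ is supported in the ball of radius $R_k$. Theorem \ref{local}, with $R=R_k$ and $\vp=1/k$, gives a representation $V_k$ in some $B_k=M_{K_k}(A)$. Let $\varphi_k$ be the product of the normalized trace with the state on $A$. It has $V_k(\F_2)$ in its centralizer, and it vanishes on $V_k(g)$ for $0<|g|\le2R_k$.

Let $B$ be the $\ell_\infty$-sum of the $B_k$. Clearly $B\prec B(\ell_2)\bo M_1\bo M_2\bo M_3$. Writing $\hat x(g)$ for the Fourier coefficients of $x$, define $w:L(\F_2)\to B$ by
$$w(x)=\Big((1+1/k)^{-1}\sum\nolimits_gm_k(g)\hat x(g)V_k(g)\Big)_k.$$
This map is c.c. by \eqref{dom}.

Let $V=(V_k)$ and $\varphi((b_k))=\lim\varphi_k(b_k)$, the limit being along a free ultrafilter. Then $\varphi(V(g))=0$ for $g\ne e$, so the $V(g)$ are orthonormal in the GNS space of $\varphi$. Compressing to their span gives a c.c. map $v:B\to B(\ell_2(\F_2))$ with matrix entries
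$$v(b)_{g,h}=\varphi(V(g)^*bV(h))=\varphi(V(gh^{-1})^*b).$$
These depend only on $gh^{-1}$, so $v(b)\in L(\F_2)$. The $g$-th Fourier coefficient of $vw(x)$ is $\lim(1+1/k)^{-1}m_k(g)\hat x(g)=\hat x(g)$. Thus $vw=Id$. Since $\F_\infty\subset\F_2$ gives $L(\F_\infty)\prec L(\F_2)$, the theorem follows.
\end{proof}

Together with \eqref{hp}, this characterizes injectivity.

\begin{cor}\label{char}
Let $M$ be a von Neumann algebra and $P=B(\ell_2)\bo M\bo M\bo M$. The following are equivalent:
\begin{itemize}
\item[{\rm(i)}] $M$ is not injective.
\item[{\rm(ii)}] $L(\F_\infty)\prec P$.
\item[{\rm(iii)}] $C(F_n,P)\le2$ for all $n$.
\item[{\rm(iv)}] $C(F_n,P)<(1+\sqrt n)/2$ for some $n$.
\end{itemize}
\end{cor}

\begin{cor}\label{four}
{\rm(i)} For any four non-injective von Neumann algebras we have $L(\F_\infty)\prec M_0\bo M_1\bo M_2\bo M_3$.

{\rm(ii)} Let $P$ be the infinite tensor power of a von Neumann algebra $M$ with respect to a faithful normal state. Then $P$ is completely isomorphic to $P\bo L(\F_\infty)$ if and only if $M$ is not injective.
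\end{cor}

\begin{proof}
For von Neumann algebras we have $Q\bo X=CB(Q_*,X)$ completely isometrically \cite{ER}. Hence $X\prec Y$ implies $Q\bo X\prec Q\bo Y$. Since $M_0$ is not of type I, it contains a copy of the injective algebra $(\bigoplus_nM_n(\CC))_\infty$. So $B(\ell_2)\prec M_0$, and (i) follows.

If $M$ is not injective, neither is $P$. Since $P\simeq P\bo P$, part (i) and its proof show that $P$, $P\bo L(\F_\infty)$ and $Y=\ell_\infty(P)$ all factor through one another. As $Y\simeq\ell_\infty(Y)$, Pe\l czy\'nski's decomposition method shows that they are completely isomorphic. If $M$ is injective, so is $P$, and \eqref{hp} rules out such an isomorphism.
\end{proof}

\begin{rem}
The embedding in Corollary \ref{four}(i) cannot in general be a unital $*$-homomorphism. Indeed, Thompson's group $F$ contains $F^4$, so by \cite{Th} the fourth tensor power of $L(F)$ contains no copy of $L(\F_2)$.
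\end{rem}

\begin{rem}
For group algebras the operators $T_s$ of Lemma \ref{orient} can be taken diagonal. A related combination of edge decompositions with random frames appears in the solution of Dixmier's problem \cite{OA}. For a general von Neumann algebra the $T_s$ do not commute, and \S\ref{unc} is designed to overcome this.
\end{rem}

\section{One factor versus three: a concrete example}\label{ex}

We now show that the tensor product in Corollary \ref{cstar} cannot be dropped.

\begin{thm}\label{counter}
There is a separable unital $C^*$-algebra $A$ with a gap such that
$$C(F_n,\K\otimes A)\ge n^{1/8}/3\qquad\text{for all }n.$$
\end{thm}

By \eqref{quarter} and \eqref{hp}, such an algebra fails the WEP, and its constants grow strictly more slowly than $\sqrt n$.

Let $A_0$ be the universal unital $C^*$-algebra generated by three contractions $t_1,t_2,t_3$ with $|t|_{oh}^2\le2\sqrt2$. It exists by the properties of $|\cdot|_{oh}$ recalled in \S\ref{bg}. The example will be $A=M_2(A_0)\otimes\mathcal O_2$, where $\mathcal O_2$ is the Cuntz algebra. Let $U_j$ denote the free unitary generators of $C^*(\F_n)$. The key property of $A_0$ is the following.

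\begin{pro}\label{key}
Let $\pi_0:A_0\to B(H)$ be a unital representation, and let $y_1,\dots,y_n\in\pi_0(A_0)'$. For any $k$ and any $x_1,\dots,x_n\in M_k(A_0)$,
$$\Big\|\sum(Id\otimes\pi_0)(x_j)(1\otimes y_j)\Big\|\le2|y|_{oh}\Big\|\sum x_j\otimes U_j\Big\|_{\min}.$$
\end{pro}

\begin{proof}
We may assume $|y|_{oh}=1/2$. Let $G=\F_n$.

\emph{A dilation.} Define $\phi(g)$ by substituting $y_j$ for $g_j$ and $y_j^*$ for $g_j^{-1}$ in the reduced word $g$. Since the $y_j$ are contractions, $\phi$ is positive definite by Bo\.zejko's theorem \cite{Bo}. Let $\sigma$ be its minimal unitary dilation, acting on $\hat H\supset H$. The formula $\pi(a)\sigma(g)\xi=\sigma(g)\pi_0(a)\xi$ ($\xi\in H$) defines a representation of $A_0$ in $\M=\sigma(G)'$. It suffices to show that $\pi\cdot\sigma$ is continuous on $A_0\otimes_{\min}C^*(G)$, because we may then amplify and compress to $\CC^k\otimes H$.

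The operator $\sum(y_j\otimes\bar y_j+y_j^*\otimes\bar y_j^*)$ has norm at most $1/2$. Take its powers and delete terms. For any finite set $F$ of words of length at least $\ell$, this gives
\begin{equation}\label{decay}
\Big\|\sum\nolimits_{g\in F}\phi(g)\otimes\overline{\phi(g)}\Big\|\le2^{1-\ell}.
\end{equation}
In particular $\sum_{|g|=\ell}|\langle\phi(g)\xi,\xi\rangle|^2\le2^{1-\ell}\|\xi\|^4$. By Haagerup's inequality \cite{H1}, a function supported on words of length $\ell$ has convolution norm at most $\ell+1$ times its $\ell_2$-norm. So for $\xi\in H$, and hence for $\xi\in\Omega=\bigcup_g\sigma(g)H$, the intertwiner
$$L_\xi:\ell_2(G)\to\hat H,\qquad\delta_g\mapsto\sigma(g)\xi$$
is bounded. Thus $\sigma$ is contained in a multiple of $\lambda$. Consequently $\M$ is semifinite, with a trace such that $\mathrm{Tr}(L_\xi L_\zeta^*)=\langle\xi,\zeta\rangle$. Since $\Omega$ is total and $G$-invariant, the operators $L_\xi L_\zeta^*$ ($\xi,\zeta\in\Omega$) are total in $L_2(\M)$.

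\emph{The maximal norm in $\M$.} Let $\Theta$ be the representation of $A_0\otimes_{\max}\bar A_0$ on $L_2(\M)$ given by $\Theta(a\otimes\bar b)z=\pi(a)z\pi(b)^*$. Take $\zeta_i=\sigma(h_i)\xi_i$ with $h_i\in G$ and $\xi_i\in H$ ($1\le i\le4$). Then
\begin{align*}
\big\langle\Theta(a\otimes\bar b)L_{\zeta_1}L_{\zeta_2}^*,L_{\zeta_3}L_{\zeta_4}^*\big\rangle
&=\sum\nolimits_g\langle\pi(a)\zeta_1,\sigma(g)\zeta_3\rangle\,\overline{\langle\pi(b)\zeta_2,\sigma(g)\zeta_4\rangle}\\
&=\Big\langle\pi_0(a)\xi_1\otimes\overline{\pi_0(b)\xi_2}\,,\ \sum\nolimits_g\phi(h_1^{-1}gh_3)\xi_3\otimes\overline{\phi(h_2^{-1}gh_4)\xi_4}\Big\rangle.
\end{align*}
The last series converges in $H\otimes\bar H$ by \eqref{cs} and \eqref{decay}. These coefficients are therefore continuous for the minimal norm, so $\Theta$ factors through $A_0\otimes_{\min}\bar A_0$. By Theorem \ref{max},
\begin{equation}\label{mx}
\Big\|\sum\pi(t_s)\otimes\overline{\pi(t_s)}\Big\|_{\M\otimes_{\max}\bar\M}=\Big\|\Theta\Big(\sum t_s\otimes\bar t_s\Big)\Big\|\le2\sqrt2.
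\end{equation}

\emph{Lifting.} The algebra $L(G)$ is QWEP and this property passes to commutants \cite{Oz}. So there is a quotient map $q:W\to\M$ with $W$ unital and WEP. Let $\mathcal J=\ker q$, with approximate unit $(e_i)$, and lift $\pi(t_s)$ to contractions $\hat t_s\in W$.

The kernel of $q\otimes\bar q$ on $W\otimes_{\max}\bar W$ is the closure of $\mathcal J\otimes\bar W+W\otimes\bar{\mathcal J}$. On this kernel, left multiplication by $(1-e_i)\otimes(1-\bar e_i)$ tends pointwise to $0$. Fix $0<r<1$. By \eqref{mx}, the contractions $r(1-e_i)\hat t_s$ satisfy the defining relation of $A_0$ for large $i$. We obtain a unital $*$-homomorphism $\pi_r:A_0\to W$ with $q\pi_r(t_s)=r\pi(t_s)$.

By Kirchberg's theorem $W\otimes_{\min}C^*(G)=W\otimes_{\max}C^*(G)$ (see \cite{Oz,P2}). Hence $(q\pi_r)\cdot\sigma$ is contractive on $A_0\otimes_{\min}C^*(G)$. As $q\pi_r\to\pi$ pointwise when $r\to1$, so is $\pi\cdot\sigma$.
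\end{proof}

\begin{proof}[Proof of Theorem \ref{counter}]
Let $B=M_k(A_0)$, and let $w:F_n\to B$ and $v:B\to F_n$ satisfy $vw=Id$. Put $x_j=w(\delta_j)$. Then
$$|x|_{oh}\le\|w\|_{cb}n^{1/4},\qquad\Big\|\sum x_j\otimes U_j\Big\|_{\min}\le\|w\|_{cb}n^{1/2}.$$
Represent $B^{**}$ in standard form. Composing $v^{**}$ with $\delta_j\mapsto\lambda(g_j)$ gives a map $B^{**}\to L(\F_n)$ of cb-norm at most $2\|v\|_{cb}$ that takes $x_j$ to $\lambda(g_j)$. By Theorem \ref{max}, followed by Proposition \ref{key} with $1\otimes y_j=Jx_jJ$,
$$n\le4\|v\|_{cb}^2\Big\|\sum x_jJx_jJ\Big\|\le8\|v\|_{cb}^2\|w\|_{cb}^2\,n^{3/4}.$$
Thus $C(F_n,M_k(A_0))\ge n^{1/8}/3$ for all $k$. Now $\K\otimes A$ is the tensor product of $A_0$ with a nuclear algebra. Its identity is therefore a pointwise limit of c.c. factorizations through the algebras $M_k(A_0)$, and the same lower bound holds for it.

It remains to check that $A$ has a gap. Let $e=e_{11}\otimes1\in A$, and let $z_0=1,z_1,\dots,z_m$ be unitaries generating $\mathcal O_2$. Consider the family formed by the unitaries $e\pm(1-e)z_l$ and
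$$u_s=\begin{pmatrix}t_s&(1-t_st_s^*)^{1/2}\\-(1-t_s^*t_s)^{1/2}&t_s^*\end{pmatrix}\otimes1\qquad(s=1,2,3).$$
We have $|(\lambda(g_s))_{s\le3}|_{oh}^2=2\sqrt2$ by \cite{AO} and Fell's principle. So $t_s\mapsto\lambda(g_s)$ defines a $*$-homomorphism $A_0\to L(\F_3)$, and hence a trace $\tau$ on $A_0$. The images of the $u_s$ under this homomorphism are diagonal. Thus, for any state $f_0$ on $\mathcal O_2$, the whole family lies in the centralizer of $f(x)=(\tau\otimes f_0)(x_{11})$.

Suppose that the square of the $oh$-norm of this family equals its cardinality. The family contains $1$, so in a faithful representation there are Hilbert--Schmidt unit vectors $\xi_i$ that asymptotically commute with it. They define a tracial state on the algebra it generates. That trace vanishes on $1-e$, which is the unit of a copy of $\mathcal O_2$. Hence $\|\xi_i-e\xi_ie\|_2\to0$, and
$$3=\lim\nolimits_i\sum\nolimits_s\langle u_s\x i_iu_s^*,\xi_i\rangle\le|(eu_se)|_{oh}^2\le2\sqrt2.$$
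This contradiction completes the proof.
\end{proof}

\begin{rem}
We do not know whether two factors suffice in Theorem \ref{main} or Corollary \ref{cstar}. Theorem \ref{counter} shows that a gap alone cannot give $L(\F_\infty)\prec B(\ell_2)\bo M$ for a single non-injective $M$ by the local method used here, but it does not disprove that statement. For a single $C^*$-algebra with a gap, the best exponent in \eqref{quarter} lies between $1/8$ and $1/4$.
\end{rem}

\end{document}
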